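\documentclass[a4paper]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\NP}{\textsf{NP}\xspace}
\newcommand{\MWIS}{\textsc{MWIS}\xspace}
\newcommand{\weight}{\mathbf{w}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Max Weight Independent Set in bounded-degree graphs\\ with a forbidden induced subdivision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph \emph{excludes} a graph $F$ if none of its induced subgraphs is a subdivision of $F$. The \textsc{Max Weight Independent Set} problem (\MWIS) is known to be polynomial-time solvable in bounded-degree graphs excluding a forest of subdivided claws, and to be \NP-hard unless $F$ is planar and subcubic.

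We determine the complexity for every $F$. For triangle-free $F$ the answer is as follows. If $F$ is subcubic and can be drawn in the plane with all vertices of degree three on the outer face, then \MWIS can be solved in time $f(F,\Delta)\cdot n^{\Oh(1)}$ in graphs of maximum degree $\Delta$ that exclude $F$. Otherwise it is \NP-hard, already for $\Delta=3$. In particular, excluding any subcubic forest makes the problem tractable in bounded-degree graphs, while excluding a large wall does not.
\end{abstract}

\section{Introduction}

An instance of \textsc{Max Weight Independent Set} (\MWIS) is a graph $G$ with weights $\weight:V(G)\to\mathbb{N}$. The goal is to compute the largest weight of a set of pairwise nonadjacent vertices. We write $n=|V(G)|$ and charge unit time for arithmetic on weights.

A \emph{subdivision} of a graph $F$ is obtained by replacing its edges with paths of length at least one. We say that $G$ \emph{excludes} $F$ if no induced subgraph of $G$ is a subdivision of $F$. This paper answers the following question: \emph{for which $F$ is \MWIS tractable in bounded-degree graphs that exclude $F$?}

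\paragraph*{State of the art.}
\MWIS is \NP-hard in planar subcubic graphs~\cite{GJ}, so only planar subcubic graphs $F$ are candidates. If we exclude a wall and also forbid the line graphs of its subdivisions, then bounded degree implies bounded treewidth, by a theorem of Korhonen~\cite{Korhonen}. Recent work relaxes the degree bound in related settings~\cite{CC,HS}, but still forbids these line graphs. Once they are allowed, treewidth is unbounded and \MWIS contains the maximum weight matching problem.

Algorithms that cope with line graphs are known for particular graphs $F$. The classical case is the claw $K_{1,3}$~\cite{Minty,Sbihi}. Lozin, Milani\v{c}, and Purcell~\cite{LMP} handled bounded-degree graphs excluding a long cycle with a pendant edge. Harutyunyan et al.~\cite{HLLM} allowed a pendant path, in subcubic graphs. Abrishami, Chudnovsky, Dibek, Pilipczuk, and Rz\k{a}\.zewski~\cite{ACDPR} gave a polynomial-time algorithm for every forest of subdivided claws, in graphs of bounded degree and, more generally, in graphs with no large biclique subgraph. Their algorithm was simplified by Bourneuf et al.~\cite{BMNP} and extended to graphs with no large induced biclique by Chudnovsky and Rz\k{a}\.zewski~\cite{CR}. For these forests, a quasipolynomial-time algorithm exists without any further assumption~\cite{GLMPPR}.

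In all these cases, each component of $F$ has at most one vertex of degree three. Chudnovsky, Pilipczuk, Pilipczuk, and Thomass\'e~\cite{CPPT} proposed to study arbitrary subcubic forests $F$. They obtained approximation schemes and subexponential algorithms for forests with few vertices of degree three. To our knowledge, the exact complexity was open for general subcubic forests even under a degree bound, and no planar subcubic $F$ was known to give a hard problem.

\paragraph*{Our results.}
A \emph{claw center} of a subcubic graph is a vertex of degree three that lies in no triangle. Let $\cC$ be the class of subcubic graphs whose triangles are pairwise disjoint and that have a plane drawing with \emph{every claw center on the outer face}. This class is closed under taking induced subgraphs.

\begin{theorem}\label{thm:alg}
For every $F\in\cC$ and every $\Delta$, \MWIS can be solved in time $f(F,\Delta)\cdot n^{\Oh(1)}$ in graphs of maximum degree at most $\Delta$ that exclude $F$. The exponent is an absolute constant.
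\end{theorem}

The class $\cC$ contains all subcubic forests, so Theorem~\ref{thm:alg} covers the bounded-degree results above. It cannot be extended further.

\begin{theorem}\label{thm:hard}
\MWIS is \NP-hard in $\cC$, even with weights bounded by a polynomial in $n$.
\end{theorem}

\begin{corollary}\label{cor:dichotomy}
Let $\mathcal F$ be any family of graphs and let $\Delta\geq3$. Consider \MWIS in graphs of maximum degree at most $\Delta$ that exclude every member of $\mathcal F$. If some member of $\mathcal F$ has a subdivision in $\cC$, the problem is polynomial-time solvable. Otherwise it is \NP-hard.
\end{corollary}

Indeed, a graph that excludes $F$ also excludes every subdivision of $F$, so in the first case Theorem~\ref{thm:alg} applies. In the second case all graphs in $\cC$ are valid instances. For example, the problem is hard when $F$ is a large wall, or $K_4$ with every edge subdivided once.

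\paragraph*{Our techniques.}
The algorithm is built on the main idea of~\cite{ACDPR}. One deletes a few vertices to obtain an \emph{extended strip decomposition}, a structure that reduces \MWIS to smaller instances and a matching problem. Branching on the deleted vertices is postponed by solving a more general problem.

\begin{center}
\fbox{\parbox{0.92\textwidth}{\textsc{Border MWIS}\\
\emph{Input:} A weighted graph $(G,\weight)$ and a set $T\subseteq V(G)$ of \emph{terminals}.\\
\emph{Task:} For each independent $J\subseteq T$, compute the largest weight $f_{G,T}(J)$ of an independent set $I$ with $I\cap T=J$.}}
\end{center}

The number of terminals is kept small by choosing decompositions that split them. We supply such decompositions for every $F\in\cC$.

\begin{theorem}\label{thm:structure}
For every $F\in\cC$ and $\Delta\geq3$ there is a constant $\gamma$ with the following property. Let $G$ have maximum degree at most $\Delta$ and exclude $F$, and let $W\subseteq V(G)$ with $|W|\geq2$. In time $f(F,\Delta)\cdot2^{|W|}n^{\Oh(1)}$ one can find a set $X$ of size at most $\gamma$ and an extended strip decomposition of $G-X$ in which every particle contains at most $\frac23|W|$ vertices of $W$.
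\end{theorem}

For subdivided claws, statements of this kind were proved in~\cite{Majewski,BMNP} with the three-in-a-tree theorem~\cite{CS}. There, finding a single long claw ends the proof. We need many claws, and we need to connect them in a prescribed way. We therefore look for claws whose three legs each have many private connections to the bulk of $W$. If we find enough of them, we attach them to one side of a grid~\cite{MSW} and remove chords by adapting Korhonen's sparsification~\cite{Korhonen}. This produces an induced subdivision of $F$.

For Theorem~\ref{thm:hard}, we view a graph in $\cC$ as a planar flow network whose supplies are controlled by Boolean variables on the outer face. The difficulty is that wires cannot cross inside the network. We encode each variable by the directions of many alternating streams. One more unit of flow can cross all these streams without reversing any of them, and its cost reveals their directions.

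\section{Preliminaries}

We write $N[U]$ for the closed neighborhood of $U$, $N(U)=N[U]\setminus U$, and $N^i[U]$ for the set of vertices at distance at most $i$ from $U$. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them; otherwise they \emph{touch}. A set is \emph{connected} if it induces a connected graph.

\subparagraph{Extended strip decompositions.}
An \emph{extended strip decomposition} $(H,\eta)$ of $G$ partitions $V(G)$ into possibly empty sets $\eta(x)$, $\eta(xy)$, $\eta(xyz)$, indexed by the vertices, edges, and triangles of a simple graph $H$. Each set $\eta(xy)$ has subsets $\eta(xy,x)$ and $\eta(xy,y)$, its \emph{interfaces} at $x$ and at $y$. Interfaces of distinct edges at the same vertex are complete to each other. Every other edge of $G$ between two parts joins $\eta(x)$ to an interface at $x$, or joins $\eta(xyz)$ to $\eta(xy,x)\cap\eta(xy,y)$ for a side $xy$ of the triangle.

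The \emph{particles} are the sets $\eta(x)$, $\eta(xyz)$, $\eta(xy)\setminus(\eta(xy,x)\cup\eta(xy,y))$, $\eta(x)\cup(\eta(xy)\setminus\eta(xy,y))$, and
\[A_{xy}:=\eta(x)\cup\eta(y)\cup\eta(xy)\cup\bigcup_z\eta(xyz).\]
A decomposition can be restricted to any induced subgraph. It can also be extended to further components, by adding an isolated vertex to $H$ for each.

A decomposition is \emph{rigid} if all interfaces are nonempty, and so is $\eta(x)$ for every isolated $x$. In that case $|V(H)|\leq2|V(G)|$, and every particle is contained in a particle $A$ with $N(A)\subseteq N(v)\cup N(v')$ for some vertices $v,v'$. (For $A=A_{xy}$, take one vertex from each interface of $xy$.) A vertex $v$ is \emph{peripheral} if $\eta(xy,x)=\{v\}$ for some vertex $x$ of degree one in $H$. We use three known results.

\begin{theorem}[\cite{CS}, in the form given in~\cite{Majewski}]\label{thm:tree}
Given a graph and three of its vertices, in polynomial time one can find either an induced tree containing them, or a rigid extended strip decomposition in which they are peripheral.
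\end{theorem}

\begin{lemma}[\cite{CPPT}, in the form given in~\cite{Majewski}]\label{lem:three}
Let $P_1,P_2,P_3$ be pairwise anticomplete induced paths, each with a peripheral end. Then no particle touches all three.
\end{lemma}

\begin{lemma}[\cite{CPPT}]\label{lem:assemble}
Given an extended strip decomposition $(H,\eta)$ of $G$ and the optimum of \MWIS in each particle, the optimum in $G$ can be computed in time polynomial in $|V(G)|+|V(H)|$.
\end{lemma}

\subparagraph{Ranks.}
A \emph{mass} on $G$ is a function $\mu:V(G)\to[0,1]$ of total value at most $1$. Induced subgraphs inherit it without rescaling. A set is \emph{heavy} if its mass exceeds $2/3$. Any three heavy sets share a vertex. A decomposition is \emph{balanced} if it has no heavy particle.

A set $Y$ \emph{shields} $U$ in $G$ if no heavy component of $G-Y$ meets $U$. The \emph{rank} $r_G(U)$ is the least size of such a set; vertices of $U$ outside $G$ are ignored. We put $\theta(G):=r_G(V(G))$, and call $U$ \emph{free} if $r_G(U)=|U|$. Ranks do not increase when we pass to an induced subgraph. Deleting $\theta(G)$ suitable vertices leaves no heavy component, and thus gives a balanced decomposition.

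Orient each separation of order less than $\theta(G)$ towards its heavy component. Since three heavy sets intersect, this defines a tangle of order $\theta(G)$, and $r_G$ is the rank function of its matroid~\cite[Section~12]{GMX}. In particular, $r_G$ is subadditive, adding a vertex raises the rank by at most one, and free sets can be built greedily.

Suppose that $\mu$ is uniform on a set $W$ with $|W|\geq2$. Then ranks and minimum shields can be found with $\Oh(2^{|W|})$ minimum vertex cut computations. Namely, $\theta(G)$ is the least size of a cut between two non-heavy sets that partition $W\cap V(G)$. The rank $r_G(U)$ is the minimum of $\theta(G)$ and the sizes of cuts between $U$ and heavy subsets of $W$.

\begin{lemma}\label{lem:rank}
Let $G$ have maximum degree at most $\Delta$, and let $U,S\subseteq V(G)$.
\begin{enumerate}
\item[(a)] $r_G(N[U])\leq(\Delta+1)\,r_G(U)$.
\item[(b)] $r_G(U)\leq r_{G-S}(U)+r_G(S)$. In particular, $\theta(G-S)\geq\theta(G)-r_G(S)$. If this bound is positive, then $G-S$ has a heavy component, whose rank in $G$ is at least $\theta(G-S)$.
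\item[(c)] Let $G'=G-N[S]$, and let $C$ be the set of vertices of $G'$ with a neighbor in $N(S)$. Then $r_{G'}(C)\geq\min\{r_G(S),\theta(G')\}$.
\item[(d)] Let $Y$ be a minimum shield of $S$, let $B$ be the heavy component of $G-Y$, and let $G'=G[B\cup Y]$. If $U\subseteq V(G')$ and $|Y|+r_{G'}(U)<\theta(G)$, then $r_G(U)\leq2r_{G'}(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), if $Y$ shields $U$, then $N[Y]$ shields $N[U]$. For (b), take the union of the two shields. The last sentence of (b) holds because shielding the heavy component of $G-S$ in $G-S$ leaves no heavy component. For (c), suppose that $Y$ shields $C$ in $G'$ and $|Y|<\theta(G')$. The heavy component of $G'-Y$ has no neighbor in $N[S]$, so it is a component of $G-Y$. Hence $Y$ shields $S$ in $G$.

For (d), let $Y'$ be a minimum shield of $U$ in $G'$. Let $B_0\subseteq B$ be the heavy component of $G-Y-Y'$, and let $B'$ be the component of $G'-Y'$ that contains it. A path from $B_0$ that avoids $Y'$ can leave $B$ only through $Y\cap B'$. So $Y'\cup(Y\cap B')$ shields $S$, and the minimality of $Y$ gives $|Y\setminus B'|\leq|Y'|$. A path from $B_0$ that avoids $Y'\cup(Y\setminus B')$ can re-enter $G'$ only through $Y\cap B'$, so it meets $G'$ only in $B'$. Thus $Y'\cup(Y\setminus B')$ shields $U$ in $G$.
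\end{proof}

\subparagraph{Rooted grids.}
A \emph{model} of a graph $R$ in $G$ assigns disjoint connected \emph{branch sets} to the vertices of $R$, so that adjacent vertices get touching sets. Applied to the tangle above, the theorem of Marx, Seymour, and Wollan reads as follows.

\begin{theorem}[\cite{MSW}]\label{thm:grid}
For all $1\leq z\leq g$ there is $\theta_0$ such that the following holds. If $\theta(G)\geq\theta_0$ and $Z$ is a free set of size $z$, then $G$ has a model of the $g\times g$ grid in which the vertices of $Z$ lie in distinct branch sets of the top row.
\end{theorem}

A \emph{pattern} is a subcubic graph drawn in a disc, whose vertices on the boundary, the \emph{roots}, have degree one. We use two standard facts. First, for each pattern $R$ there is $h$ such that every grid with at least $h$ rows and columns has a model of $R$ with the roots at any prescribed vertices of the top row, in their boundary order. (Approximate the drawing in a fine grid, and use additional rows to route the roots.) Second, as $R$ is subcubic, every model of $R$ contains a subdivision of $R$ in which each root is any prescribed vertex of its branch set.

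\section{The algorithm: Proof of Theorem~\ref{thm:alg}}

In this section we assume Theorem~\ref{thm:structure} and $\Delta\geq3$. Particles overlap, so recursing on them would put $\Delta$ into the exponent. We recurse on disjoint pieces with small boundaries instead. A similar device appears in~\cite{CR}.

\begin{lemma}\label{lem:pieces}
Given an extended strip decomposition $(H,\eta)$ of a graph $G_0$ of maximum degree at most $\Delta$, in polynomial time one can find a set $Q$ and a decomposition $(H,\eta')$ of $G_0$ such that:
\begin{enumerate}
\item each component of $G_0-Q$ lies in a particle of $(H,\eta)$ and has at most $3\Delta$ neighbors;
\item each particle of $(H,\eta')$ is a union of components of $G_0-Q$ and of at most $2\Delta$ vertices of $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $x\in V(H)$ \emph{active} if at least two interfaces at $x$ are nonempty. Then each interface at $x$ has at most $\Delta$ vertices, and their union has at most $2\Delta$. Let $Q$ be the union of all interfaces at active vertices.

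No edge of $G_0-Q$ joins the sets of two edges of $H$. If an edge of $G_0-Q$ joins $\eta(xy)$ to $\eta(x)$, then $x$ is inactive, so all neighbors of $\eta(x)$ are in $\eta(xy)$. If it joins $\eta(xy)$ to $\eta(xyz)$, then $x$ and $y$ are inactive, so all neighbors of $\eta(xyz)$ are in $\eta(xy)$. Hence each component of $G_0-Q$ lies in a particle.

While some inactive $x$ has a nonempty interface $\eta(xy,x)$, do the following. Move $\eta(x)$ into $\eta(xy)$, move each $\eta(xyz)$ into $\eta(y)$, and declare $\eta(xy,x)$ empty. The result is a decomposition, since $\eta(xyz)$ had neighbors only in interfaces at $y$. Let $\eta'$ be the final one. Now $Q$ is the union of all interfaces. So each component of $G_0-Q$ lies in one part, and its neighbors lie in the interfaces at one vertex or in at most three interfaces. Both claims follow.
\end{proof}

Let $\gamma$ be given by Theorem~\ref{thm:structure}, and put $\tau:=3(\gamma+3\Delta+1)$. We solve \textsc{Border MWIS} recursively on pairs $(G',T)$, where $G'$ is an induced subgraph of $G$ and $|T|<\tau$. The first call is $(G,\emptyset)$. If $|V(G')|\leq\tau$, we use brute force.

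Otherwise, choose any set $W\supseteq T$ of size $\tau$. Apply Theorem~\ref{thm:structure} to $G'$ and $W$, and then Lemma~\ref{lem:pieces} to the decomposition of $G'-X$. For each component $C$ of $G'-X-Q$, recurse on
\[G_C:=G'[N_{G'}[C]],\qquad T_C:=(W\cap C)\cup N_{G'}(C).\]
This is allowed, because $|T_C|\leq\frac23\tau+\gamma+3\Delta<\tau$.

To combine the results, iterate over the independent sets $J\subseteq W\cup X$. Put $G_J:=G'-(W\cup X)-N(J)$, and restrict $(H,\eta')$ to $G_J$. For a particle $A$ of $(H,\eta')$, the optimum of \MWIS in $A\cap V(G_J)$ equals
\[\max_{J'}\Big(\weight(J')+\sum_{C\subseteq A}\big(f_{G_C,T_C}((J\cup J')\cap T_C)-\weight((J\cup J')\cap T_C)\big)\Big).\]
Here $J'$ ranges over the at most $2^{2\Delta}$ independent subsets of $A\cap Q\cap V(G_J)$. Indeed, the term for $C$ is the largest weight of an independent subset of $C\setminus W$ with no neighbor in $J\cup J'$. Lemma~\ref{lem:assemble} now gives the optimum in $G_J$. Adding $\weight(J)$ and maximizing over all $J$ with a given intersection with $T$ yields $f_{G',T}$.

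For the running time, note that the nonterminal vertices of the subcalls form disjoint subsets of $V(G')\setminus W$. Hence the nonempty sets $W\setminus T$ of distinct non-leaf calls are disjoint. So there are at most $n$ such calls. Each has at most $n$ children and takes time $f(F,\Delta)\cdot n^{\Oh(1)}$. This proves Theorem~\ref{thm:alg}.

\section{Balanced decompositions: Proof of Theorem~\ref{thm:structure}}

Fix $\Delta\geq3$. In this section $G$ has maximum degree at most $\Delta$ and carries a mass, and constants may depend on $\Delta$. For fixed parameters, the constructions in Lemmas~\ref{lem:trim}--\ref{lem:many} use polynomially many rank computations and calls to Theorem~\ref{thm:tree}.

A \emph{triple} consists of three pairwise anticomplete connected sets $L_1,L_2,L_3$, its \emph{legs}. Let $S$ be their union; the \emph{rank} of the triple is $r_G(S)$. A \emph{contact} of $L_i$ is a vertex $v\notin N[S]$ with a neighbor, its \emph{link}, that has a neighbor in $L_i$ and none in the other legs. The triple is \emph{$K$-exposed} if, for each leg, its contacts have rank at least $K$ in $G-N[S]$. A \emph{tripod} is a triple together with a \emph{center}: a vertex outside $S$ with a neighbor in every leg.

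\subsection{Finding one tripod}

Legs of large rank need not be exposed, since one leg may surround another. The next lemma repairs this.

\begin{lemma}\label{lem:trim}
For every $K\geq1$ there is $\kappa=\kappa(K)$ with the following property. Let $\theta(G)\geq4(\Delta+1)\kappa$, let $(L_1,L_2,L_3)$ be a triple whose legs have rank at least $\kappa$, and let $x_i\in L_i$. Then one can find a $K$-exposed triple $(L_1',L_2',L_3')$ of rank at most $4(\Delta+1)\kappa$ that either satisfies $x_i\in L_i'\subseteq L_i$ for all $i$, or has a center.
\end{lemma}

\begin{proof}
Define
\[M_1:=(\Delta+2)K,\quad M_2:=2\Delta M_1+1,\quad M_3:=M_1+M_2+2\Delta^2,\quad M_4:=\Delta M_3(M_3+M_1),\]
and $\kappa:=3(M_4+K+\Delta^2)$. By growing a connected set from $x_i$, we may assume that each leg has rank exactly $\kappa$.

While the contacts of some leg $L_i$ have rank at least $K+\Delta^2$, delete from $L_i$ a vertex other than $x_i$, keeping it connected. This is possible, as a single vertex has fewer than $\Delta^2$ contacts. The graph $G-N[S]$ only grows, the other legs lose no contacts, and $L_i$ loses at most $\Delta^2$. So the contacts of a leg that has ever been shortened keep rank at least $K$.

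From now on $L_1,L_2,L_3$ and $S$ denote the final sets, and $G_S:=G-N[S]$. If the triple is $K$-exposed, we are done. Otherwise some leg was never shortened, so $r_G(S)\geq\kappa$. Also $\theta(G_S)\geq\kappa$, by Lemma~\ref{lem:rank}(a) and~(b). By Lemma~\ref{lem:rank}(c), the vertices of $G_S$ with a neighbor in $N(S)$ have rank at least $\kappa$ in $G_S$. The contacts account for less than $3(K+\Delta^2)$. Hence, after renumbering, there is a set $I$ of size $M_4$, free in $G_S$, such that each $v\in I$ has a neighbor $y(v)$ with neighbors in both $L_1$ and $L_2$. We will use one of the vertices $y(v)$ as a center.

Say that $v\in I$ \emph{sees} a set if $y(v)$ has a neighbor in it. Each member of $I$ sees at most $\Delta$ vertices, and each vertex is seen by at most $\Delta^2$ members. Grow a connected set $A\subseteq L_1$ until the set $I_0$ of members that see it satisfies $M_3-\Delta^2\leq|I_0|\leq M_3$. Partition $L_2$ into at most $\Delta M_3$ connected parts, each containing exactly one vertex seen by a member of $I_0$. Some part is seen by at least $M_3+M_1$ members of $I$. Grow this part inside $L_2$ to a connected set $B$ seen by between $M_2$ and $M_2+\Delta^2$ members of $I_0$.

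Now at least $M_2$ members see both $A$ and $B$. Moreover, there are sets $I_A,I_B\subseteq I$ of size $M_1$ such that the members of $I_A$ see $A$ but not $B$, and those of $I_B$ see $B$ but not $A$.

Let $Y$ be the set of vertices of $G_S$ adjacent to $y(v)$ for some $v\in I_A\cup I_B$. Since $|Y|<M_2$ and $I$ is free, the heavy component of $G_S-Y$ contains a member $v_0$ that sees both $A$ and $B$. This component has rank at least $\kappa-|Y|\geq K$ in $G_S$. Grow in it a connected set $L\ni v_0$ with $r_{G_S}(L)=K$. Then $(A,B,L)$ is a triple with center $y(v_0)$. By Lemma~\ref{lem:rank}(b), its rank is at most $3(\Delta+1)\kappa+K$.

It remains to check exposure, and it suffices to compute ranks in $G_S-N[L]$. As $L$ avoids $Y$, the vertices of $I_A\setminus N[L]$ are contacts of $A$. Their rank is at least $M_1-(\Delta+1)K=K$. The same holds for $B$. For $L$, apply Lemma~\ref{lem:rank}(c) in $G_S$. We have $\theta(G_S-N[L])\geq K$, and the neighbors of $L$ in $G_S$ have no neighbors in $A\cup B$.
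\end{proof}

\begin{lemma}\label{lem:one}
For every $K\geq1$ there is $g(K)$ such that one can find either
\begin{itemize}
\item a set $X$ with $|X|\leq g(K)$ and a balanced decomposition of $G-X$, or
\item a $K$-exposed tripod whose triple has rank at most $g(K)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $K':=(\Delta+1)^2(\kappa(K)+3)$ and $g(K):=4(\Delta+1)^2\kappa(K')$. We may assume that $\theta(G)>g(K)$. Grow three connected sets of rank $\kappa(K')$, each inside the heavy component left after deleting the closed neighborhoods of the earlier ones. This is possible by Lemma~\ref{lem:rank}(a) and~(b). Lemma~\ref{lem:trim} turns them into a $K'$-exposed triple $(Z_1,Z_2,Z_3)$. Its union $Z$ satisfies $r_G(N[Z])\leq g(K)$.

Let $G_Z:=G-N[Z]$, and let $\Phi_i$ be the set of vertices of $N(Z)$ whose neighbors in $Z$ all lie in $Z_i$. Form $\widehat G$ from $G[V(G_Z)\cup\Phi_1\cup\Phi_2\cup\Phi_3]$ by adding vertices $z_1,z_2,z_3$ and making each set $\Phi_i\cup\{z_i\}$ a clique. Apply Theorem~\ref{thm:tree} to $\widehat G$ and $z_1,z_2,z_3$.

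Suppose that we get a tree, and take it minimal. It contains exactly one vertex of each $\Phi_i$, so it is a subdivided claw with leaves $z_i$, and it uses no added edge inside $\Phi_i$. Let $c$ be its vertex of degree three. Let $L_i$ consist of $Z_i$ and the vertices of the tree strictly between $c$ and $z_i$. Then $(L_1,L_2,L_3)$ is a triple of $G$ with center $c$. The contacts of $Z_i$ lie in $N^2[Z_i]$, so $r_G(L_i)\geq K'/(\Delta+1)^2\geq\kappa(K)$. Apply Lemma~\ref{lem:trim}, with $x_i$ a neighbor of $c$. Both of its outcomes give the required tripod.

Now suppose that we get a rigid decomposition. We claim that it is balanced. Otherwise there is a heavy particle $A$ whose neighborhood in $\widehat G$ is dominated by two vertices. The set $Y_0:=N_{\widehat G}(A)\cap V(G_Z)$ then has size at most $2\Delta$. For every $Y\supseteq Y_0$, a heavy component of $G_Z-Y$ meets $A$ and avoids its neighborhood, so it lies in $A$.

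For $i=1,2,3$, choose a contact of $Z_i$ in the heavy component of $G_Z-Y_{i-1}$. Let $y_i$ be its link, and put $Y_i:=Y_{i-1}\cup(N^2[y_i]\cap V(G_Z))$. These contacts exist because $|Y_2|<K'$. The links $y_1,y_2,y_3$ are pairwise nonadjacent. So the three paths $z_iy_i$ are pairwise anticomplete in $\widehat G$ and touch $A$, contrary to Lemma~\ref{lem:three}.

Finally, let $X$ be a minimum shield of $N[Z]$. The heavy component of $G-X$ lies in $G_Z$. Restrict the decomposition to it, and add the other components of $G-X$.
\end{proof}

\subsection{Finding many tripods}

A \emph{$(k,M)$-system} in $G$ consists of:
\begin{itemize}
\item $k$ pairwise anticomplete tripods, with union $U$ (including the centers);
\item an induced subgraph $G^*$ of $G-N[U]$;
\item for each leg $L$, a set $C_L$ of rank at least $M$ in $G^*$, such that each $v\in C_L$ has a neighbor outside $U$, its link, whose neighborhood in $U$ is a nonempty subset of $L$.
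\end{itemize}

\begin{lemma}\label{lem:many}
For all $k,M$ there is $\gamma$ such that one can find either a $(k,M)$-system, or a set $X$ with $|X|\leq\gamma$ and a balanced decomposition of $G-X$.
\end{lemma}

\begin{proof}
For $j=k,\ldots,1$ define
\[K_j:=M+(\Delta+1)^2\Big(1+\sum_{i>j}\rho_i\Big),\qquad \rho_j:=2g(K_j)+1.\]
Put $\gamma:=2(\Delta+1)^3\sum_j\rho_j$. We may assume that $\theta(G)>\gamma$. We construct tripods with vertex sets $U_1,\ldots,U_k$ such that $r_G(U_j)\leq\rho_j$.

In step $j$, take a minimum shield $Y$ of $N^3[U_1\cup\dots\cup U_{j-1}]$. It has size at most $\gamma/2$. Let $B$ be the heavy component of $G-Y$, and let $G_j:=G[B\cup Y]$. By minimality, each vertex of $Y$ has a neighbor in $B$. So $G_j$ is at distance at least three from the earlier tripods.

Apply Lemma~\ref{lem:one} to $G_j$ and $K_j$. If it returns a set $X$ and a decomposition, restrict the latter to $B\setminus X$ and add the other components of $G-Y$. This is a balanced decomposition of $G-(X\cup Y)$, and we stop. Otherwise we obtain a tripod $U_j$ with center $c_j$, and $r_G(U_j)\leq\rho_j$ by Lemma~\ref{lem:rank}(d).

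After $k$ steps, let $G^*:=G-N[U]-N^2[\{c_1,\ldots,c_k\}]$. For a leg $L$ of $U_j$, let $C_L$ consist of its contacts in $G_j$ that belong to $G^*$. Their links are not adjacent to $c_j$. Nor are they adjacent to other tripods, as the tripods are at pairwise distance at least three.

The contacts of $L$ have rank at least $K_j$ in $G_j-N[U_j\setminus\{c_j\}]$. Deleting $N^2[c_j]$ and the sets $N^2[U_i]$ for $i>j$ turns this graph into an induced subgraph of $G^*$. By Lemma~\ref{lem:rank}(a) and~(b), the rank drops by at most $K_j-M$.
\end{proof}

\subsection{Connecting the tripods}

Call an edge \emph{safe} if one of its ends has degree at most two, or if both ends have degree three and a common neighbor. A safe edge stays safe in every induced subgraph that contains it. The next lemma is a rooted variant of Korhonen's sparsification~\cite{Korhonen}, and its proof follows his.

\begin{lemma}\label{lem:sparse}
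For all $m\geq3$, $D$, and $M'$ there is $M$ with the following property. Let $J$ be a graph of maximum degree at most $D$ with a mass, and let $T_1,\ldots,T_m$ be disjoint sets of leaves, each of rank at least $M$. Then $J$ has an induced subgraph in which all edges are safe and, for some mass, each $T_i$ has rank at least $M'$.
\end{lemma}

\begin{proof}
Color the edges with a number of colors depending only on $D$, so that the \emph{balls} $N[\{u,v\}]$ of edges $uv$ of the same color are pairwise disjoint. It suffices to make the edges of one color safe, since we can then repeat the argument for each color.

Contract the balls of this color, adding up the masses. The image of each $T_i$ has rank at least $M/(2D)$. Put $z:=mM'$. For large $M$, we can greedily choose a free set $Z$ of size $z$, with $M'$ vertices taken from each image.

Let $R$ be the following pattern. Start with the $z\times z$ grid and attach a root above each column. Split each vertex of degree four into two adjacent vertices, so that both its row and its column use the new edge. Thus $R$ has $z$ disjoint columns starting at the roots, and $z$ disjoint rows, each meeting every column. By Theorem~\ref{thm:grid}, for large $M$ the contracted graph contains a subdivision of $R$ whose roots are the vertices of $Z$.

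Lift each edge of this subdivision to an edge of $J$, and each root to a leaf from its set $T_i$. This marks at most three vertices in each ball. In each ball keep only a minimal connected set containing the marked vertices. Let $J'$ be induced by these sets and by the uncontracted vertices of the subdivision.

It is well known that such a minimal set induces a path, a subdivided claw, or a triangle with a possibly trivial path attached at each vertex. The ball of $uv$ contains all neighbors of $u$ and $v$. Hence $uv$ is safe in $J'$, if it survives.

Give $J'$ the uniform mass on the $z$ chosen leaves. Deleting fewer than $M'$ vertices leaves some row, and all but fewer than $M'$ columns, intact. Together they lie in one component. This component is heavy because $m\geq3$, and it meets every $T_i$.
\end{proof}

\begin{lemma}\label{lem:build}
For every $F\in\cC$ there are $k,M$ such that every graph of maximum degree at most $\Delta$ with a $(k,M)$-system contains an induced subdivision of $F$.
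\end{lemma}

\begin{proof}
We first enlarge $F$ within $\cC$. Complete each vertex of degree at most one to a triangle with two new vertices, and add a disjoint $K_{2,3}$. Now $F$ has minimum degree at least two and has $q\geq1$ claw centers. We choose $k$ large in terms of $q$, put $m:=3k$, and choose $M$ large in terms of $F$, $k$, and $\Delta$.

\emph{The grid.} For each leg $L$ and each $v\in C_L$, attach a new leaf to $v$ in $G^*$. For such a leaf $t$, let $y(t)$ be the link of $v$ for $L$. The leaves form $m$ classes, each of rank at least $M$, in a graph of maximum degree at most $2\Delta$. Lemma~\ref{lem:sparse} gives an induced subgraph $J$ with only safe edges, in which the classes still have large rank. Choose a free set with $M_0$ leaves from each class, where $M_0>m^2(\Delta+1)^2$. Theorem~\ref{thm:grid} gives a model of a large grid in $J$, with these leaves in distinct branch sets of the top row.

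Select one of the $M_0$ leaves from each class uniformly at random. Say that $t$ \emph{disturbs} a leaf $t'$ of another class if $y(t')\in N[y(t)]$, or if $y(t)$ has a neighbor in a branch set of the column of $t'$. A leaf disturbs at most $(\Delta+1)^2$ leaves of any one class. So for some selection, no selected leaf disturbs another. We call the selected leaves \emph{roots}, and order them along the top row.

The links of the roots have at most $m\Delta$ neighbors. As the grid is large, it has a \emph{band} of many consecutive rows whose branch sets contain none of these neighbors.

\emph{Arranging the roots.} Let $a_i<b_i<c_i$ be the roots of tripod $i$. By Ramsey's theorem we can keep $3q$ tripods, renumbered $1,\ldots,3q$, so that the relative order of the roots of tripods $i<j$ does not depend on $i$ and $j$. Each of the sequences $(a_i)$, $(b_i)$, $(c_i)$ is then monotone. Either all $a_i$ precede all $b_j$, or the two sequences \emph{interleave}: $a_1<b_1<a_2<b_2<\cdots$, possibly with the indices reversed. The same holds for $(b,c)$ and for $(a,c)$.

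We form $q$ \emph{groups} of three consecutive roots, and some \emph{pairs} of consecutive roots. If $(a,c)$ interleave, the roots of each tripod are consecutive. We take $q$ of these triples as the groups, and use no pairs.

Otherwise $b$ cannot interleave with both $a$ and $c$, since up to reversing the indices this would give $c_1<b_2<a_3$. By symmetry, assume that all $a_i$ precede all $b_j$. For $i=2,5,\ldots,3q-1$, take $\{a_{i-1},a_i,a_{i+1}\}$ as a group. If all $b$'s precede all $c$'s, pair $b_i$ with $b_{i-1}$ and $c_i$ with $c_{i+1}$. If they interleave, pair $b_i$ with the preceding root and $c_i$ with the following root. In both cases, two roots of tripod $i$ are paired with a root of tripod $i-1$ and a root of tripod $i+1$. Roots in no group or pair are discarded.

\emph{The pattern.} Draw $F$ in a disc with exactly its claw centers on the boundary. Split each claw center into three consecutive leaves, which we identify with a group. For each pair, add an edge close to the boundary; it causes no crossing, as paired roots are consecutive. Finally, subdivide every edge ten times. Call the resulting pattern $R$. Only finitely many patterns arise for a given $F$, so we may assume that the band is large enough for each of them.

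Take a model of $R$ in the band, and extend each root upwards along its column. We obtain a subgraph $\Sigma$ of $J$ that is a subdivision of $R$ with the prescribed roots. Outside the band, $\Sigma$ consists only of initial segments of the paths leaving the roots, each in its own column.

Let $uv$ be a chord of $\Sigma$. The roots are leaves of $J$, so $u$ and $v$ have degree at least two in $\Sigma$. Since $uv$ is safe, both have degree three in $J$ and degree two in $\Sigma$, and they have a common neighbor $w$. Necessarily $uw$ and $vw$ are edges of $\Sigma$.

As long as there is such a chord with $w$ of degree two in $\Sigma$, delete $w$ and use the chord instead. Every edge of the final $\Sigma$ spans at most two edges of the original one, so paths keep at least half of their length. Each remaining chord joins two neighbors of a vertex of degree three, and there is at most one for each such vertex. So $V(\Sigma)$ induces the graph $\Sigma$ with some vertices of degree three replaced by triangles.

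\emph{Restoring the claws.} For a root $t$, the neighbors of $y(t)$ in $\Sigma$ lie on the initial segment of the path leaving $t$, and include the neighbor of $t$. Replace the part of this path before the last such neighbor by $y(t)$. The links used are distinct and pairwise nonadjacent, and each has neighbors in only one leg and in no center.

In a tripod with three used roots, join the center to each link by a shortest path through the corresponding leg. In a tripod with two used roots, join the two links by a shortest path through the tripod. Together with the paths for the pairs, this completes each group to an induced subdivided claw. We obtain an induced subgraph of $G$ that is a subdivision of $F$, except that some vertices of degree three may be replaced by triangles. Each such vertex lies in a triangle of $F$.

Finally, consider a triangle $xx'x''$ of $F$ in which $x$ was replaced by a triangle. Let this new triangle play the role of $xx'x''$, and delete the path representing $x'x''$. If $x'$ has degree three in $F$, keep only an induced path from the new triangle through the position of $x'$ to its third edge. If $x'$ has degree two, delete the path representing $xx'$, except for its end in the new triangle. Do the same for $x''$. The triangles of $F$ are disjoint, so these changes do not interfere. The result is an induced subdivision of $F$.
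\end{proof}

To prove Theorem~\ref{thm:structure}, take $k$ and $M$ from Lemma~\ref{lem:build}, and apply Lemma~\ref{lem:many} with the uniform mass on $W$. Since $G$ excludes $F$, the outcome is a balanced decomposition. Each rank computation takes time $2^{|W|}n^{\Oh(1)}$, which gives the claimed running time.

\section{Claws on the outer face: Proof of Theorem~\ref{thm:hard}}

We reduce from \textsc{Max Cut}~\cite{GJS}. Let the instance have vertices $1,\ldots,p$ and edges $e_1,\ldots,e_m$, where $m\geq1$. We describe a cut by a vector $s\in\{-1,1\}^p$.

\subsection{A planar flow problem}

Create a node $(i,j,\ell)$ for all $1\leq i\leq p$, $1\leq j\leq m+1$, and $j\leq\ell\leq2m+3-j$. Its \emph{depth} is
\[d:=\min\{\ell-j,\ 2m+3-j-\ell\}.\]
For fixed $i$ and $j$, exactly the first and the last node have depth zero. There are three kinds of undirected edges.
\begin{itemize}
\item An \emph{inner} edge joins $(i,j,\ell)$ and $(i,j,\ell+1)$. Its capacity is $2$, and its price is the sum of the depths of its ends.
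\item A \emph{joining} edge connects the last node for $(i,j)$ to the first node for $(i+1,j)$, with $i$ taken modulo $p$. Its capacity is $1$ and its price is $0$.
\item A \emph{radial} edge joins each node $(i,j,\ell)$ of depth $d\geq1$ to $(i,j+1,\ell)$, which has depth $d-1$. Its capacity is $2d-1$ and its price is $0$.
\end{itemize}
For each $j$, the inner and joining edges form a cycle, \emph{ring} $j$. We draw the rings concentrically with ring $1$ outermost. This is a plane drawing.

Given $s$, the \emph{sign} of $(i,j,\ell)$ is $\sigma:=(-1)^\ell s_i$. A node of ring $1$ with depth $d$ has supply $\sigma(2d+1)$, and all other nodes have supply zero. We consider integral flows that meet these supplies and respect the capacities. An edge may be used in either direction, and we pay its price per unit.

Call a flow \emph{regular} if it has the following form for some $\delta_1,\ldots,\delta_{m+1}\in\{-1,0,1\}$.
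\begin{itemize}
\item Each radial edge is saturated, inwards if its ends are positive and outwards otherwise.
\item The flow on ring $j$ is the sum of a circulation of value $\delta_j$ and one unit along each inner edge, from its positive to its negative end.
\end{itemize}

\begin{lemma}\label{lem:flow}
There is an efficiently computable integer $B_0$, independent of $s$, such that every choice of the $\delta_j$ gives a flow of price $B_0$, and every flow that is not regular has price at least $B_0+1$.
\end{lemma}

\begin{proof}
Suppose that the radial edges are saturated as described. Then the supplies and radial edges bring a net amount of $2\sigma$ to each node of positive depth, and $\sigma$ to each node of depth zero. The unit flows on the inner edges balance exactly these amounts. Hence the flow on each ring is determined up to a circulation, whose value is at most one in absolute value because of the joining edges. So the regular flows are feasible, and they are the only flows that saturate the radial edges in this way.

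Give each node the potential $\sigma d$. For any flow, multiply the flow on each edge by the potential drop along it, and sum over all edges. By conservation, the result is $B:=\sum d(2d+1)$, where the sum ranges over ring $1$.

Joining edges contribute zero. The drop along an inner edge, from its positive to its negative end, equals its price. So inner edges contribute at most the price of the flow, with equality for regular flows. The inward drop along a radial edge is $\sigma$. So radial edges contribute at most their total capacity $B'$, with equality only for regular flows. The lemma follows with $B_0:=B-B'$.
\end{proof}

Now multiply all prices by $4m+1$. For each edge $e_j=uv$, add $1$ to the prices of the two inner edges
\[(u,j,j)(u,j,j+1)\qquad\text{and}\qquad(v,j,j+1)(v,j,j+2).\]
In a regular flow, the inner edge from a node of sign $\sigma$ to the next node carries $1+\sigma\delta_j$ units. So the extra payment for $e_j$ is
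\[2+(-1)^j(s_u-s_v)\,\delta_j.\]
Its minimum over $\delta_j$ is $0$ if $s_u\neq s_v$, and $2$ otherwise. The extra payments of a regular flow total at most $4m$, so optimal flows are regular. Therefore the minimum price over all $s$ and all flows is
\begin{equation}\label{eq:price}
(4m+1)B_0+2(m-\mathrm{maxcut}).
\end{equation}

\subsection{From flows to independent sets}

We now apply three standard local replacements.

First, replace each edge of capacity $c$ by $c$ pairs of opposite arcs, each with unit capacity and the price of the edge. At each node of ring $1$ with depth $d$, replace the supply by dangling arcs drawn in the outer face. There are $2d+1$ entering arcs, which must be used exactly when $\sigma=1$, and $2d+1$ leaving arcs, which must be used exactly when $\sigma=-1$.

Second, replace each node that has $t$ incident arcs by a grid with $t$ columns and $2t$ rows, whose arcs have unit capacity and price zero. Attach the $t$ arcs to the tops of the columns, in their cyclic order. Direct a column downwards for an entering arc and upwards for a leaving arc. Direct the rows alternately left and right. Split every grid vertex into an entry node and an exit node, joined by a \emph{middle} arc of unit capacity. The entering arcs at a grid vertex are consecutive, so the drawing stays plane.

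Any equally large sets of entering and leaving arcs of the old node can be routed through its grid. Indeed, match them in a noncrossing way. Connect each pair through a row of the appropriate direction, below the rows used by the pairs nested in it. These paths are vertex-disjoint. Conversely, the grid conserves flow. So the minimum price is unchanged.

Third, each node now has one middle arc $a$ and at most two other arcs $b,b'$. Conservation says that exactly one of the statements ``$a$ is unused'', ``$b$ is used'', ``$b'$ is used'' holds. Replace the node by a clique with one vertex for each of its statements. The two ends of a non-dangling arc give two vertices with the same statement; join them by a path of length two.

For each $i$, draw a path $z_1z_2\ldots$ in the outer face, with one vertex for each dangling arc at the nodes $(i,1,\ell)$, in their order. The vertex $z_a$ stands for the statement $s_i=(-1)^a$. Join $z_a$ to the vertex of the $a$-th dangling arc by a path. This path has length two if the arc must be used when $s_i=(-1)^a$, and length three otherwise.

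The resulting graph $G$ is plane and subcubic, and its triangles are disjoint. Its only claw centers are vertices $z_a$, which lie on the outer face. Thus $G\in\cC$.

Let $\mathcal K$ consist of the cliques that replace nodes, and of all edges of $G$ outside these cliques. An independent set that meets every member of $\mathcal K$ alternates along each added path. So these independent sets correspond exactly to the pairs consisting of a vector $s$ and a flow for $s$.

For each arc of positive price, charge this price to one vertex that states that the arc is used. Let $\Lambda$ exceed the sum of all charges. Give each vertex weight $\Lambda$ times the number of members of $\mathcal K$ that contain it, minus its charge. An independent set then has weight $\Lambda$ times the number of members it meets, minus its total charge. Since flows exist, the maximum weight is $\Lambda|\mathcal K|$ minus the value~\eqref{eq:price}. The size of $G$ and all weights are polynomial in $p+m$. This proves Theorem~\ref{thm:hard}.

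\section{Conclusion}

Corollary~\ref{cor:dichotomy} leaves two natural directions open. First, our reduction uses weights, and we do not know whether the unweighted problem is \NP-hard in $\cC$. Second, the degree bound is used throughout the proof of Theorem~\ref{thm:structure}. For forests of subdivided claws it can be replaced by forbidding a biclique~\cite{ACDPR,CR}, and one may ask for the same here.

\begin{question}
Let $F\in\cC$ and $s\geq1$. Is \MWIS polynomial-time solvable in graphs that exclude $F$ and have no $K_{s,s}$ subgraph?
\end{question}

\end{document}
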